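# Stationary large deviations and the additivity principle for the Kipnis–Marchioro–Presutti model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the two main predictions of macroscopic fluctuation theory for the boundary-driven Kipnis–Marchioro–Presutti (KMP) model. First, the stationary energy profile of the chain satisfies a large deviation principle with the non-local, non-convex rate function of Bertini, Gabrielli and Lebowitz. Second, the large deviations of the current obey the Bodineau–Derrida additivity principle, at every value of the current and in every dimension. Both results hold for a class of energy and particle models containing the generalized KMP and harmonic models. The proofs use neither integrability nor a dynamical large deviation principle.

## 1. Introduction

### 1.1 Previous results

The KMP model [KMP] is the standard stochastic model of heat conduction. Its mobility is quadratic and its equilibrium measures have only exponential tails. The superexponential estimates behind macroscopic fluctuation theory are therefore unavailable, and two basic predictions have remained unproved.

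**The stationary profile.** Bertini, Gabrielli and Lebowitz [BGL] derived formula (4) below from a dynamical large deviation principle (LDP) that is not proved. The formula was interpreted in [B2] as a contraction over a hidden temperature. De Masi, Ferrari and Gabrielli [DFG] showed that the steady state is indeed a mixture of product measures, and [GRT] extended this to related models.

The formula is sometimes quoted as known on this basis. However, [DFG] proves covariance bounds and a law of large numbers for the mixing law, not an LDP. Carinci, Franceschini, Frassek, Giardinà and Redig [CFFGR] obtained the LDP for the integrable harmonic process, whose mixing law is exactly Dirichlet. They note that their result does not cover KMP or its generalizations.

**The current.** Bodineau and Derrida [BD] conjectured that the scaled cumulant generating function of the current is
$$\sup_{j,\rho}\Big\{\lambda j-\int_0^1\frac{(j+D\rho')^2}{4\chi(\rho)}\,dx\Big\}.$$
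Here $D$ is the diffusivity, $\chi$ is the mobility, and $\rho$ is a *time-independent* profile with the reservoir densities as boundary values. For quadratic $\chi$ this has the closed form (5) below [ILW]. The extension to higher dimensions was proposed in [ABDS].

This additivity principle holds for symmetric exclusion. It fails for KMP on a ring, where travelling waves cause a dynamical phase transition [B1]. For the open KMP chain there is numerical support [HG, SDA], but the known sufficient conditions do not apply, even at the macroscopic level [SA].

Among recent rigorous results, Heydecker [He] proved a dynamical lower bound along smooth paths on the torus and found pathological finite-cost paths in $d\ge2$. Giardinà and Sasamoto [GS] treat a different limit, that of large spin on a lattice.

We prove both predictions from the microscopic dynamics.

### 1.2 The models

Fix $\alpha>0$ (this is $2s$ in [CFFGR]). For $(U,V)\in[0,1]^2$ and a pair of reals $(z_1,z_2)$, put
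$$z_1'=z_1+U(z_2-z_1),\qquad z_2'=z_2-V(z_2-z_1).\tag{1}$$
An *exchange rule* is a measure $\nu$ on $[0,1]^2\setminus\{0\}$, symmetric in $(U,V)$, with $0<\int U\,d\nu<\infty$, such that
$$\int\Big[\prod_{l=1,2}(1-h_l'z_l)^{-\alpha}-\prod_{l=1,2}(1-h_lz_l')^{-\alpha}\Big]d\nu=0\quad\text{whenever all }h_lz_m<1.\tag{2}$$

To check the examples, recall that $E(By_1+(1-B)y_2)^{-\alpha_1-\alpha_2}=y_1^{-\alpha_1}y_2^{-\alpha_2}$ for $B\sim\mathrm{Beta}(\alpha_1,\alpha_2)$ and $y_1,y_2>0$.

* **KMP:** $U\sim\mathrm{Beta}(\alpha,\alpha)$ and $V=1-U$. Both terms in (2) integrate to $E(1-h_1'z_1')^{-2\alpha}$, where $h_1'$ and $z_1'$ use independent Beta variables.
* **Harmonic:** $\nu=\nu_0\otimes\delta_0+\delta_0\otimes\nu_0$ with $\nu_0(du)=u^{-1}(1-u)^{\alpha-1}du$. Differentiating in $y$ gives $\int[(1-uy)^{-\alpha}-1]\,\nu_0(du)=-\log(1-y)$. Hence the relative change of either product in (2) integrates to $\log\frac{(1-h_1z_1)(1-h_2z_2)}{(1-h_1z_2)(1-h_2z_1)}$.
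* **Swap:** $U=V=1$. The two products coincide.

Fix a bulk rule $\nu$ supported on $\{U+V\le1\}$, and set
$$D=\int U\,d\nu,\qquad D_0=\int U(1-U)\,d\nu .$$
We assume $D_0>0$. Fix also an arbitrary exchange rule $\nu_\partial$ for the boundary.

Let $\Lambda=\{1,\dots,n-1\}\times(\mathbb Z/n\mathbb Z)^{d-1}$. Sites with $i_1=0$ or $i_1=n$ are *reservoir sites*, with parameters $T_L>0$ and $T_R>0$ respectively. An edge is a pair $e=(i,j)$ with $j=i+\mathbf e_l$ and at least one end in $\Lambda$. It carries a Poisson process of marks $(U,V)$ with intensity $dt\,d\nu_e$. Here $\nu_e=\nu$ for bulk edges and $\nu_e=\nu_\partial$ for edges meeting a reservoir. At a mark the following happens.

* **Energy model.** The pair $(\xi_i,\xi_j)$ becomes $((1-U)\xi_i+V\xi_j,\ U\xi_i+(1-V)\xi_j)$.
* **Particle model.** Independently, each particle at $i$ moves to $j$ with probability $U$, and each particle at $j$ moves to $i$ with probability $V$.

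Before each exchange, a reservoir site is resampled from the equilibrium law with its parameter $T$. This law is Gamma for energies and negative binomial for particles, with shape $\alpha$ and mean $\alpha T$.

The original KMP model is the energy model with $\alpha=1$, the KMP rule in the bulk and the swap rule at the boundary. The process of [CFFGR] is the particle model with the harmonic rule everywhere.

### 1.3 Results

The equilibrium law has density $e^{-\beta\xi-p(\beta)}$ with respect to a fixed measure, where
$$\beta(T)=1/T,\quad p(\beta)=-\alpha\log\beta\qquad\text{(energies)},$$
$$\beta(T)=\log(1+1/T),\quad p(\beta)=-\alpha\log(1-e^{-\beta})\qquad\text{(particles)}.$$
Let $s(\rho)=\inf_{\beta>0}\{\beta\rho+p(\beta)\}$, a concave increasing function.

Let $\mathcal M$ and $\mathcal P$ be the finite positive measures and the probability measures on $[0,1]$, with the weak topology. The subscript "ac" denotes the density of the absolutely continuous part. For $g\in\mathcal P$ and $\pi\in\mathcal M$, put $u_g(x)=g([0,x])$ and $\tau_g=T_L+(T_R-T_L)u_g$, and define
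$$J(g)=-\alpha\int_0^1\log g_{\rm ac}\,dx,\qquad \mathcal G(\pi,g)=\int\beta(\tau_g)\,d\pi+\int_0^1\big[p(\beta(\tau_g))-s(\pi_{\rm ac})\big]dx .$$

**Theorem 1 (stationary profile).** *Let $d=1$ and $T_L<T_R$. In the steady state, $\pi^n=\frac1n\sum_{i\in\Lambda}\xi_i\delta_{i/n}$ satisfies the LDP in $\mathcal M$ with speed $n$ and good rate function*
$$\mathcal S(\pi)=\min_{g\in\mathcal P}\{\mathcal G(\pi,g)+J(g)\}.\tag{3}$$
*If $\pi=\rho\,dx$, the minimum equals the infimum over smooth positive densities $g$. For the energy model this reads*
$$\mathcal S(\rho)=\alpha\inf_\tau\int_0^1\Big[\frac{\rho}{\alpha\tau}-1-\log\frac{\rho}{\alpha\tau}-\log\frac{\tau'}{T_R-T_L}\Big]dx,\tag{4}$$
*where $\tau$ is smooth, $\tau'>0$, $\tau(0)=T_L$ and $\tau(1)=T_R$.*

For particles, (3) restricted to densities is the functional of [CFFGR]. Because of the exponential tails, $\mathcal S$ can also be finite on measures with a singular part.

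Let $Q_t$ be the net amount received from the left reservoir during $[0,t]$. For $\lambda\in\mathbb R$ put
$$(a,b)=(\lambda T_L,\,-\lambda T_R)\ \text{ for energies},\qquad (a,b)=\big(T_L(e^\lambda-1),\,T_R(e^{-\lambda}-1)\big)\ \text{ for particles}.$$
Let $\omega=1-(1-a)(1-b)$, and let $\mathcal I$ be the open interval $\{\lambda: a<1,\ b<1\}$.

**Theorem 2 (additivity principle).** *Let $d\ge1$ and $t_n/n^2\to\infty$. Start from any deterministic configurations of total mass $O(n^d)$. For every $\lambda\in\mathcal I$,*
$$\lim_{n\to\infty}\frac{\log E\,e^{\lambda Q_{t_n}}}{t_nn^{d-2}}=\mu(\lambda):=\begin{cases}\alpha D\,(\arcsin\sqrt\omega)^2,&0\le\omega<1,\\ -\alpha D\,(\operatorname{arsinh}\sqrt{-\omega})^2,&\omega<0.\end{cases}\tag{5}$$
*Moreover, $Q_{t_n}/(t_nn^{d-2})$ satisfies the LDP on $\mathbb R$ with speed $t_nn^{d-2}$ and rate function $j\mapsto\sup_{\lambda\in\mathcal I}\{\lambda j-\mu(\lambda)\}$.*

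Since $t_n$ is arbitrary, (5) also holds when the limsup or liminf in $t$ is taken before $n\to\infty$. Thus these open models have no dynamical phase transition in the current, in any dimension.

### 1.4 Method

Both theorems reduce to the hidden temperature process. Condition (2) expresses its $SL_2$ symmetry, whose role in macroscopic fluctuation theory was observed in [TKL]. We use (2) to identify test functions for which the quadratic part of the Hamiltonian has a fixed sign, *however large the microscopic gradients are*. For these functions, Fatou's lemma replaces the superexponential estimate.

The main work is to show that this restricted class of test functions determines the answer. The Hamilton–Jacobi viewpoint and the use of correctors follow [FK]. Lemma 5 is a one-sided form of the one-block argument of [GPV]. We do not prove a path-space LDP.

## 2. Duality

For $\theta\in[0,1]^\Lambda$, set $\theta_i=0$ if $i_1\le0$ and $\theta_i=1$ if $i_1\ge n$. For $e=(i,j)$ write $g_e=\theta_j-\theta_i$, and define $(\theta_i',\theta_j')$ by (1). Let $\theta^e$ be the configuration in which the ends of $e$ *that lie in $\Lambda$* take these new values.

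Given $a,b<1$, define the weight
$$w_e=\begin{cases}(1-a\theta_i')^{-\alpha}&\text{if }i_1=0,\\ (1-b(1-\theta_j'))^{-\alpha}&\text{if }j_1=n,\\ 1&\text{otherwise},\end{cases}$$
and the operators
$$L_{a,b}\phi(\theta)=\sum_e\int[w_e\phi(\theta^e)-\phi(\theta)]\,d\nu_e,\qquad L=L_{0,0}.$$
The operator $L$ generates the hidden temperature process, a Feller pure-jump process of finite variation. Let $S_t$ be the positive semigroup obtained by weighting its paths with the product of the $w_e$. Then $\frac d{dt}S_t\phi=S_tL_{a,b}\phi$ for $\phi\in C^1$.

In $d=1$ the nondecreasing configurations form a compact invariant set, because $U+V\le1$ in the bulk. Let $P_n$ be a stationary law of $L$ on this set.

**Lemma 3.**

1. *For $\lambda\in\mathcal I$ and initial state $\xi$, we have $|\log E\,e^{\lambda Q_t}-\log S_t1(\mathbf 1)|\le|\lambda|\sum_i\xi_i$.*
2. *For $d=1$ the steady state is unique. It is obtained by sampling $\theta\sim P_n$ and then independent equilibrium variables with parameters $\tau_i=T_L+(T_R-T_L)\theta_i$.*

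For the KMP and harmonic rules, part 2 is due to [DFG, CFFGR, GRT].

*Proof.* Use the duality function $\prod_ie^{h_i\xi_i}$ for energies and $\prod_i(1+h_i)^{\xi_i}$ for particles. Given its mark, an exchange acts on this function by applying (1) to $(h_i,h_j)$. We condition on the marks and integrate out the exchanges from last to first. The time-reversed marks have the same law as the original ones.

For part 1, take $h_i=\lambda(\theta_i-1)$ for energies and $h_i=(e^{-\lambda}-1)(1-\theta_i)$ for particles, including at reservoir sites. Consider an energy exchange with a left reservoir site $i$, which holds $\xi_i$ before and $\tilde\xi_i$ after. It contributes
$$\lambda(\xi_i-\tilde\xi_i)+h_j\tilde\xi_j=(\lambda+h_i')\xi_i+h_j'\xi_j$$
to the exponent. Averaging over $\xi_i$ gives the factor $(1-a\theta_i')^{-\alpha}$. For particles the factor is $E(e^\lambda(1+h_i'))^{\xi_i}$, which again equals $(1-a\theta_i')^{-\alpha}$. On the right, both models give $(1-T_Rh_j')^{-\alpha}=w_e$.

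So $E\,e^{\lambda Q_t}$ is $S_t$ applied to the duality function, evaluated at $\theta=\mathbf 1$. The duality function lies between $e^{\pm|\lambda|\sum\xi_i}$, which proves part 1.

If the rules have infinite mass, first discard the marks with $U+V<\varepsilon$ and then let $\varepsilon\to0$. The sum of $U+V$ over the marks in $[0,t]$ has all exponential moments, $w_e=e^{O(U+V)}$, and $\mathcal I$ is open. Hence both sides are uniformly integrable and converge.

For part 2, take $h\in[-1,0]^\Lambda$ with $h=0$ at the reservoirs. The same computation gives a weighted dual generator $L^*$ acting on $h$, with reservoir weights $(1-Th')^{-\alpha}\le1$. Applied edge by edge, (2) says that $L^*$ and $L$ act identically on $\Psi(h,\theta)=\prod_i(1-h_i\tau_i)^{-\alpha}$. Thus $L^*\int\Psi\,dP_n=0$. Since $\int\Psi\,dP_n$ is the generating function of the mixture, the mixture is stationary.

Finally, the mean of the unweighted process $h(t)$ solves a Dirichlet heat equation, so $h(t)\to0$ in probability. The generating function of $\xi(t)$ therefore forgets the initial state, which gives uniqueness. ∎

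Taking $h_1=h_2=1$ in (2) and making an affine change of variable gives the identity on which the rest of the paper relies. If $\ell$ is affine and positive between $\theta_i$ and $\theta_j$, then
$$\int\Big[\Big(\frac{\ell(\theta_i')\ell(\theta_j')}{\ell(\theta_i)\ell(\theta_j)}\Big)^{-\alpha}-1\Big]d\nu_e=0.\tag{6}$$

## 3. Test functions with a sign

Let $\Omega_n$ be either $[0,1]^\Lambda$ or, in $d=1$, the set of nondecreasing configurations. Put
$$x_i=i_1/n,\qquad \Pi_\theta=n^{-d}\sum_{i\in\Lambda}\delta_{(x_i,\theta_i)},\qquad \mathcal E(\theta)=n^{2-d}\sum_eg_e^2 .$$
The measure $\Pi_\theta$ lies in the compact space of subprobability measures on $[0,1]^2$. A *test functional* has the form
$$F(\Pi)=\int f_0\,d\Pi+\tfrac12\iint K\,d\Pi\,d\Pi,$$
where $f_0$ and $K$ are $C^3$ and $K$ is symmetric. Associate with it
$$f(x,v)=f_0(x,v)+\int K(x,v;\cdot)\,d\Pi,\qquad q=f_{vv}-f_v^2/\alpha .$$
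The dependence of $f$ and $q$ on $\Pi$ is left implicit.

We say that $F$ has **type** $\sigma\in\{+1,-1\}$ if there is $c>0$ such that, for all large $n$, all $\theta\in\Omega_n$ and $\Pi=\Pi_\theta$:

* **(T1)** $\sigma q(x_i,v)\ge c$ for every edge $(i,j)$ and every $v$ between $\theta_i$ and $\theta_j$;
* **(T2)** $f_v(0,0)=\alpha a$ and $f_v(1,1)=-\alpha b$.

Set $W(\theta)=n^dF(\Pi_\theta)$ and
$$H_e=\int\big(w_ee^{W(\theta^e)-W(\theta)}-1\big)d\nu_e,\qquad H=\sum_eH_e=e^{-W}L_{a,b}e^W .$$
Below, $c$ and $C$ denote positive constants independent of $n$ and $\theta$.

**Lemma 4.** *If $F$ has type $\sigma$, then for every edge*
$$-Cg_e^2-C|g_e|/n\le\sigma H_e\le-cg_e^2+C|g_e|/n.\tag{7}$$
*In particular,*
$$\sigma n^2H_e\le C,\qquad \sigma n^{2-d}H\le C-c\,\mathcal E.\tag{8}$$
*For a bulk edge $e=(i,i+\mathbf e_l)$ and $\gamma=ng_e$,*
$$n^2H_e=-D_0\,q(x_i,\theta_i)\gamma^2-D\,1_{\{l=1\}}f_{xv}(x_i,\theta_i)\gamma+O\big((|\gamma|+|\gamma|^3)/n\big).\tag{9}$$

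*Proof.* Write $g=g_e$. Since $F$ is quadratic in $\Pi$,
$$W(\theta^e)-W(\theta)=\sum_{m\in e\cap\Lambda}[f(x_m,\theta_m')-f(x_m,\theta_m)]+O\big(n^{-d}(U+V)^2g^2\big).\tag{10}$$
For a bulk edge, Taylor expansion at $(x_i,\theta_i)$ turns this into
$$(U-V)gf_v+\Big(\frac{U^2+V^2}2-V\Big)g^2f_{vv}-1_{\{l=1\}}\frac{Vg}nf_{xv}+O\big((U+V)(|g|^3+|g|/n^2)\big).$$
Exponentiate and integrate. The coefficient of $g^2$ is $-D_0f_{vv}+\frac12f_v^2\int(U-V)^2d\nu$. By (6) this vanishes for $f=-\alpha\log v$, so $\frac12\int(U-V)^2d\nu=D_0/\alpha$. This proves (9).

For (7), drop the remainder in (10) and replace each $x_m$ by a single value $x$. Take $x=x_i$, except that $x=1$ on right boundary edges. This changes $H_e$ by $O(|g|/n)$.

Let $y=e^{-f(x,\cdot)/\alpha}$. Then $y''=-qy/\alpha$, so by (T1), $-\sigma y''$ lies between two positive constants on the interval from $\theta_i$ to $\theta_j$. For $m\in e$, let $y_m=y$ if $m\in\Lambda$. If $m$ is a reservoir site, let $y_m$ be the tangent line of $y$ at $\theta_m$. In the latter case, (T2) says that $w_e=(y_m(\theta_m')/y(\theta_m))^{-\alpha}$. Hence
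$$H_e=\int\Big[\Big(\frac{y_i(\theta_i')y_j(\theta_j')}{y(\theta_i)y(\theta_j)}\Big)^{-\alpha}-1\Big]d\nu_e+O(|g|/n).$$

Let $\ell$ be the chord of $y$ between $\theta_i$ and $\theta_j$. Then $\sigma(y_i-\ell)(\theta_i')$ is comparable to $U(1-U)g^2$ if $i\in\Lambda$, and to $Ug^2$ if $i$ is a reservoir site. The same holds at $j$ with $V$ in place of $U$. The functions $y_i,y_j,\ell$ are bounded away from $0$ and $\infty$, since $a,b<1$.

Subtract (6) and apply the mean value theorem. This shows that $-\sigma$ times the last integral is comparable to $g^2$, which is (7). ∎

We next pass to the limit. For $i\in\Lambda$, define the slow variable and the rescaled gradient field by
$$Z_i=(x_i,\theta_i,\Pi_\theta),\qquad \gamma^i_l(z)=n(\theta_{i+z+\mathbf e_l}-\theta_{i+z}),\quad z\in\mathbb Z^d .$$
Let $\mathcal O$ be the countable family of functions $G(Z,\gamma)=\phi(Z)\zeta(\gamma)$ of the following form. The factor $\phi$ is a monomial in $x$, $v$ and the moments of $\Pi$, where $Z=(x,v,\Pi)$. The other factor is
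$$\zeta(\gamma)=R^2\tanh(\gamma_l(0)/R)\tanh(\gamma_l(z)/R),\qquad R\in\mathbb N,\ 1\le l\le d,\ z\in\mathbb Z^d.$$
Put $\bar G=n^{-d}\sum_{i\in\Lambda}G(Z_i,\gamma^i)$. Since $G$ is bounded and Lipschitz,
$$n^d\,|\bar G(\theta^e)-\bar G(\theta)|\le C_G\min\{1,(U+V)n|g_e|\}.\tag{11}$$

**Lemma 5.** *Along a sequence $n\to\infty$, let $m_n$ be probability measures on $\Omega_n$ such that*
$$\sup_n m_n(\mathcal E)<\infty,\qquad m_n(L\bar G)\to0\quad\text{for all }G\in\mathcal O.$$
*Sample $\theta\sim m_n$ and, independently, a uniform $i\in\Lambda$. Along a subsequence, $Z_i$ converges in law to some $Z=(X,\Theta,\Pi)$. There is a square-integrable, $Z$-measurable vector $\Gamma\in\mathbb R^d$ with the following properties.*

*Given $\Pi$, the pair $(X,\Theta)$ has law $\Pi$. For every $\chi\in C^2([0,1]^2)$,*
$$E[\chi_x(X,\Theta)+\chi_v(X,\Theta)\Gamma_1\mid\Pi]=\chi(1,1)-\chi(0,0).\tag{12}$$
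*For every $F$ of type $\sigma$, along this subsequence,*
$$\limsup\ \sigma n^{2-d}m_n(H)\le\sigma D\,E\big[-q(X,\Theta)|\Gamma|^2-f_{xv}(X,\Theta)\Gamma_1\big].\tag{13}$$

*Proof.* **Step 1: the limit.** The coordinates of $\gamma^i$ are bounded in $L^2$. So $(Z_i,\gamma^i)$ converges in law to some $(Z,\gamma)$ along a subsequence, and $\gamma$ is a square-integrable gradient field. Put $\Gamma=E[\gamma(0)\mid Z]$.

A fixed shift of $i$ changes its law by $o(1)$ in total variation, and changes $Z_i$ by $o(1)$ in probability. Hence the law of $\gamma$ given $Z$ is translation invariant. The assertion about the law of $(X,\Theta)$ follows from the definition of $\Pi_\theta$.

Telescope $\chi(x_i,\theta_i)$ along each row and average over the rows. This gives
$$\chi(1,1)-\chi(0,0)=n^{-d}\sum_{i\in\Lambda}\big[\chi_x(x_i,\theta_i)+\chi_v(x_i,\theta_i)\gamma_1^i(0)\big]+O((1+\mathcal E)/n).$$
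Multiplying by a continuous function of $\Pi_\theta$ and passing to the limit proves (12).

**Step 2: second moments.** Let $\mathcal L$ be the generator of the bulk dynamics of $\gamma$ on $\mathbb Z^d$. An exchange at $(y,y+\mathbf e_k)$ adds to $\gamma$ the field $\gamma_k(y)\nabla\psi_k(\cdot-y)$, where $\psi_k=U\delta_0-V\delta_{\mathbf e_k}$.

In $m_n(L\bar G)$, the changes of the slow variables contribute $O(1/n)$. The sites within bounded distance of the reservoirs contribute $O(n^{-1/2})$, by Cauchy–Schwarz. The function $\mathcal L\zeta$ is local and continuous, with at most linear growth. Therefore $E[\phi(Z)\mathcal L\zeta]=0$.

Uniformly in $R$, $|\mathcal L\zeta|$ is bounded by a local quadratic form in $\gamma$. Letting $R\to\infty$ and varying $\phi$ gives
$$E\big[\mathcal L(\gamma_l(0)\gamma_l(z))\mid Z\big]=0.\tag{14}$$

Condition on $Z$, and define
$$\mathcal C(z)=E[\gamma(0)\cdot\gamma(z)\mid Z],\qquad r(z)=\sum_kE[\gamma_k(0)^2\mid Z]\int\sum_y\psi_k(y)\psi_k(y+z)\,d\nu .$$
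Since $\gamma$ is a gradient, $\mathcal L\gamma_l=D\Delta\gamma_l$, where $\Delta$ is the lattice Laplacian. Also,
$$\sum_{l,y}\nabla_l\psi(y)\nabla_l\psi(y+z)=-\Delta_z\sum_y\psi(y)\psi(y+z).$$
Summing (14) over $l$ therefore gives $\Delta(2D\mathcal C-r)=0$.

A bounded harmonic function on $\mathbb Z^d$ is constant, so $2D\mathcal C-r=2D\mathcal C_\infty$ for a constant $\mathcal C_\infty$. The function $r$ has finite support. Hence $\mathcal C_\infty$ is the limiting conditional mean square of the average of $\gamma$ over large boxes, and $\mathcal C_\infty\ge|\Gamma|^2$. At the origin, $r(0)=2(D-D_0)\mathcal C(0)$. We conclude that
$$D_0\,E[|\gamma(0)|^2\mid Z]=D\,\mathcal C_\infty\ge D|\Gamma|^2.\tag{15}$$

**Step 3: Fatou's lemma.** By (8), the variables $\sigma n^2H_e$ are uniformly bounded above. In particular, boundary edges contribute at most $O(1/n)$ to $\sigma n^{2-d}H$. Skorokhod representation, (9) and Fatou's lemma give
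$$\limsup\sigma n^{2-d}m_n(H)\le E\big[-\sigma qD_0|\gamma(0)|^2-\sigma Df_{xv}\gamma_1(0)\big].$$
Since $\sigma q(X,\Theta)\ge0$, inequality (15) yields (13). ∎

## 4. Proof of Theorem 2

In this section $\Omega_n=[0,1]^\Lambda$ and $K=0$, so $f=f_0$. Put
$$\mu_n=(t_nn^{d-2})^{-1}\log S_{t_n}1(\mathbf 1).$$
By Lemma 3, (5) is equivalent to $\mu_n\to\mu(\lambda)$.

**Proposition 6.** *If $F$ has type $\sigma$, then*
$$\limsup\sigma\mu_n\le\sup\ \sigma D\,E\big[-q(X,\Theta)|\Gamma|^2-f_{xv}(X,\Theta)\Gamma_1\big].$$
*The supremum is over square-integrable $(X,\Theta,\Gamma)\in[0,1]^2\times\mathbb R^d$ satisfying (12) without the conditioning.*

*Proof.* Fix a real number $\mu_*<\limsup\sigma\mu_n$, and enumerate $\mathcal O=\{G_1,G_2,\dots\}$. For $M\in\mathbb N$ and $\mathbf c\in[-M,M]^M$, set
$$W_{\mathbf c}=W+\sigma n^{d-2}\sum_{k\le M}c_k\bar G_k,\qquad H_{\mathbf c}=e^{-W_{\mathbf c}}L_{a,b}e^{W_{\mathbf c}}.$$
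We have $|w_ee^{W(\theta^e)-W(\theta)}-1|\le C(U+V)|g_e|$. Together with (11), this gives
$$\Big|\sigma n^{2-d}(H_{\mathbf c}-H)-\sum_kc_kL\bar G_k\Big|\le C_Mn^{-d}\sum_e|g_e|\le C_M(1+\mathcal E)/n .$$

Positivity of $S_t$ and Gronwall's inequality give
$$\sigma\log S_te^{W_{\mathbf c}}\le\sigma W_{\mathbf c}+t\max\sigma H_{\mathbf c}.$$
Moreover, $|W_{\mathbf c}|\le C_Mn^d=o(t_nn^{d-2})$. So for each $M$ there is $n=n_M\ge M$ such that
$$\min_{\mathbf c}\max_\theta\Big[\sigma n^{2-d}H+\sum_kc_kL\bar G_k+\frac{1+\mathcal E}M\Big]\ge\mu_*.$$
By the minimax theorem, some probability measure $m_n$ on $\Omega_n$ satisfies
$$m_n\Big(\sigma n^{2-d}H+\frac{1+\mathcal E}M\Big)-M\sum_{k\le M}|m_n(L\bar G_k)|\ge\mu_* .$$
Let $M\to\infty$. By (8), $m_n(\mathcal E)$ stays bounded and $m_n(L\bar G_k)\to0$ for each $k$. Lemma 5 now bounds $\mu_*$ by the stated supremum. ∎

We now construct matching test functions of the two types. Suppose $\omega\ne0$, and define $\delta>0$, a curve $\mathbf v(\varphi)$ in $\mathbb R^2$ and a bilinear form as follows.

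* If $\omega>0$, take $\delta=\arcsin\sqrt\omega<\pi/2$, $\mathbf v(\varphi)=(\cos\varphi,\sin\varphi)$, and the Euclidean product.
* If $\omega<0$, take $\delta=\operatorname{arsinh}\sqrt{-\omega}$, $\mathbf v(\varphi)=(e^{-\varphi},e^\varphi)$, and $\langle(P,R),(\tilde P,\tilde R)\rangle=\frac12(P\tilde R+\tilde PR)$.

Thus $\langle\mathbf v(\varphi),\mathbf v(\tilde\varphi)\rangle$ equals $\cos(\varphi-\tilde\varphi)$ or $\cosh(\varphi-\tilde\varphi)$, respectively. Put $\varphi_x=\frac\pi4+\delta(x-\frac12)$ and
$$z_0=\mathbf v(\varphi_0),\qquad z_1=\sqrt{\tfrac{1-a}{1-b}}\ \mathbf v(\varphi_1),\qquad z(v)=(1-v)z_0+vz_1=(P(v),R(v)).$$
The affine functions $P$ and $R$ are positive on $[0,1]$. Since $\cos\delta$, respectively $\cosh\delta$, equals $\sqrt{(1-a)(1-b)}$, we have
$$\frac{\langle z(v),z_0\rangle}{\langle z_0,z_0\rangle}=1-av,\qquad \frac{\langle z(v),z_1\rangle}{\langle z_1,z_1\rangle}=1-b(1-v).\tag{16}$$
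The vector $z(v)$ is a positive multiple of $\mathbf v(\Phi(v))$, where $\Phi$ increases from $\varphi_0$ to $\varphi_1$.

**Upper bound.** Take
$$f(x,v)=-\alpha\big[(1-k(x))\log P(v)+k(x)\log R(v)\big],$$
with $k(x)=\sin^2\varphi_x$ if $\omega>0$, and $k\equiv\frac12$ if $\omega<0$. At $(0,0)$ and $(1,1)$ we have $f_v=-\alpha\langle z,z_1-z_0\rangle/\langle z,z\rangle$, so (16) gives (T2).

Put $w=\log(R/P)$. Then $w'>0$ and
$$q=\alpha k(1-k)w'^2,\qquad f_{xv}=-\alpha k'w'.$$
So $F$ has type $+1$.

If $\omega>0$, then pointwise
$$-q|\Gamma|^2-f_{xv}\Gamma_1\le\frac{\alpha k'^2}{4k(1-k)}=\alpha\delta^2 .$$
If $\omega<0$, then $f_{xv}=0$, and (12) gives $E[w'(\Theta)\Gamma_1]=w(1)-w(0)=2\delta$. By Jensen's inequality, $E[-q|\Gamma|^2]\le-\alpha\delta^2$.

In both cases Proposition 6 gives $\limsup\mu_n\le\mu(\lambda)$.

**Lower bound.** For $\varepsilon\ge0$, take
$$f^\varepsilon=-\alpha\log y^\varepsilon,\qquad y^\varepsilon(x,v)=\langle z(v),\mathbf v(\varphi_x)\rangle+\varepsilon(v-x)^2>0.$$
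Again (16) gives (T2). Since $q=-2\alpha\varepsilon/y^\varepsilon$, the type is $-1$ when $\varepsilon>0$.

We have $f^\varepsilon_x(0,0)=f^\varepsilon_x(1,1)=0$. Proposition 6 and (12) with $\chi=f_x^\varepsilon$ therefore give
$$\liminf\mu_n\ge D\inf E[-f^\varepsilon_{xv}\Gamma_1]=D\inf E[f^\varepsilon_{xx}]\ge D\min f^\varepsilon_{xx}.$$
As $\varepsilon\to0$, $f_{xx}^\varepsilon$ converges uniformly to $f^0_{xx}$, which equals
$$\frac{\alpha\delta^2}{\cos^2(\Phi(v)-\varphi_x)}\ge\alpha\delta^2\quad(\omega>0),\qquad -\frac{\alpha\delta^2}{\cosh^2(\Phi(v)-\varphi_x)}\ge-\alpha\delta^2\quad(\omega<0).$$
Hence $\liminf\mu_n\ge\mu(\lambda)$.

This proves (5) except at the one or two points where $\omega=0$. There it follows from convexity in $\lambda$.

The function $\mu$ is analytic on $\mathcal I$. At each endpoint of $\mathcal I$ the function $1-\omega$ has a simple zero, so $\mu'$ maps $\mathcal I$ onto $\mathbb R$. The Gärtner–Ellis argument [DZ, §2.3] then gives the full LDP. ∎

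## 5. Large deviations of the hidden temperature

From now on $d=1$, $a=b=0$, and $\Omega_n$ is the set of nondecreasing configurations. Put
$$g^\theta=\sum_{i=1}^n(\theta_i-\theta_{i-1})\delta_{i/n}\in\mathcal P.$$

**Theorem 7.** *Under $P_n$, $g^\theta$ satisfies the LDP in $\mathcal P$ with speed $n$ and rate function $J$.*

Since $\mathcal P$ is compact and metrizable, every subsequence has a further subsequence satisfying an LDP [DZ, Lemma 4.1.23]. Fix such a subsequence, with rate function $I$. It suffices to show that $I=J$.

### 5.1 A Hamilton–Jacobi inequality

Let $\Pi_g$ be the image of Lebesgue measure under $x\mapsto(x,u_g(x))$. The map $g\mapsto\Pi_g$ is continuous and injective. Write $F(g)=F(\Pi_g)$. If $g$ has an $L^2$ density, also denoted $g$, put
$$\mathcal H_F(g)=-\int_0^1\big[q(x,u_g(x))\,g(x)^2+f_{xv}(x,u_g(x))\,g(x)\big]dx,$$
where $f$ and $q$ are evaluated at $\Pi=\Pi_g$.

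**Proposition 8.** *If $F$ has type $\sigma$, then some maximizer $g$ of $F-I$ has an $L^2$ density and satisfies $\sigma\mathcal H_F(g)\ge0$.*

*Proof.* Let $m_n=e^WP_n/P_n(e^W)$. Stationarity gives $m_n(H)=0$. Hence $m_n(\mathcal E)\le C$ by (8), and then $m_n(|H|)\le C/n$ by (7). Applying stationarity to $e^W\bar G$ and using (11) gives
$$0=m_n(H\bar G)+m_n(L\bar G)+O\Big(\frac1n\,m_n\Big(\sum_e|g_e|\Big)\Big).$$
Since $\sum_e|g_e|=1$, we get $m_n(L\bar G)\to0$. So Lemma 5 applies.

We have $W(\theta)=nF(g^\theta)+O(1)$. By Varadhan's lemma, $g^\theta$ concentrates under $m_n$ on the set of maximizers of $F-I$. The limit in Lemma 5 is therefore $\Pi=\Pi_g$ for a random maximizer $g$. Given $g$, the variable $X$ is uniform, $\Theta=u_g(X)$, and $\Gamma=\Gamma(X,g)$.

Apply (12) with $\chi=\phi(x)v$, where $\phi$ is a polynomial. Almost surely,
$$\int_0^1\phi(x)\Gamma(x,g)\,dx=\phi(1)-\int_0^1\phi'u_g\,dx=\int\phi\,dg .$$
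Thus $g$ has density $\Gamma(\cdot,g)\in L^2$. Inequality (13) now reads $E[\sigma\mathcal H_F(g)]\ge0$. ∎

### 5.2 A functional inequality

Formally, $\mathcal H_{\kappa J}(g)=-\alpha\kappa(1-\kappa)\int(g'/g)^2$. If we could take $F=\kappa J$ with $\kappa<1$, Proposition 8 would give $I\ge\kappa J$. We therefore need a regularization of $J$ that has type $+1$ and keeps this sign for all $\kappa<1$. The next lemma provides it.

Let $g$ be a probability density in $L^2[0,1]$. Extend it to an even $2$-periodic function, and put $u(x)=\int_0^xg$. Let $\langle\cdot\rangle$ now denote the average in $x$ over a period. For $\varepsilon\in(0,1)$ and $0<r\le1$, define
$$M(x,r)=u(x+r)-u(x)+\varepsilon r\in[\varepsilon r,3],\qquad h(x,r)=\frac{g(x+r)-g(x)}{M(x,r)},$$
$$Y_+(x,r)=\frac{r(g(x)+\varepsilon)}{M(x,r)},\qquad Y_-(x,r)=\frac{r(g(x)+\varepsilon)}{M(x-r,r)} .$$
For a kernel $k\ge0$ on $(0,1]$, put
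$$\mathcal D[k]=\int_0^1k(r)\langle h(\cdot,r)^2\rangle\,dr,\qquad \mathcal N[k]=\Big\langle\Big(\int_0^1k(r)\frac{Y_+-Y_-}r\,dr\Big)^2\Big\rangle .$$

Fix a smooth nonincreasing function $\psi$ with $\psi=1$ on $[0,\frac12]$ and $\psi=0$ on $[1,\infty)$. For $\eta,r_0\in(0,\frac12)$, let $k=k_1+k_2$, where
$$k_1(r)=\eta r^{\eta-1}\psi(r)\big(1-\psi(r/r_0)\big),\qquad k_2(r)=r_0^{\eta/2-1}(r/r_0)^{10}\,\psi\big(r/(2r_0)\big).$$
Then $\int k_1\le1$ and $\int k_2\le Cr_0^{\eta/2}$.

**Lemma 9.** *Given $\varepsilon$ and $\eta$, for all sufficiently small $r_0$ we have $\mathcal N[k]\le(1+\eta)\mathcal D[k]$ for every $g$.*

*Proof.* Put
$$A(r)=\langle(Y_\pm-1)^2\rangle,\qquad B(r)=\langle Y_\pm-1-\log Y_\pm\rangle\ge0.$$
These do not depend on the sign, because $Y_-(x,r)=Y_+(-x,r)$.

**Step 1: two exact relations.** Let $Y_*(x,r)=Y_-(x+r,r)$. Then $rh=Y_*-Y_+$ and $r\partial_rY_+=Y_+(1-Y_*)$. Hence $B$ is locally absolutely continuous, with $rB'=-\langle(Y_+-1)(Y_*-1)\rangle$. It follows that
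$$r^2\langle h^2\rangle=2A+2rB'.\tag{17}$$
The inequality $Y_+Y_-\ge1+\log(Y_+Y_-)$ can be rewritten as
$$-(Y_+-1)(Y_--1)\le(Y_+-1-\log Y_+)+(Y_--1-\log Y_-).$$
Therefore
$$\langle(Y_+-Y_-)^2\rangle\le2A+4B.\tag{18}$$

**Step 2: a crude bound.** We have
$$\frac{1-Y_+(x,r)}r=\frac1r\int_0^r\frac{g(x+t)-g(x)}{M(x,r)}\,dt.$$
For $t\ge r/2$, the modulus of the integrand is at most $|h(x,t)|$. For $t<r/2$, it is at most $|h(x,t')|+|h(x+t,t'-t)|$ for every $t'\in[3r/4,r]$. Averaging over $t'$ and using Cauchy–Schwarz gives
$$\frac{A(r)}{r^2}\le\frac Cr\int_{r/4}^r\langle h(\cdot,t)^2\rangle\,dt .$$
Since $k_2(r)\le4^{10}k_2(t)$ for $t\in[r/4,r]$, we obtain
$$\int k_2\,\frac A{r^2}\,dr\le C\,\mathcal D[k_2].\tag{19}$$
In particular, $\mathcal N[k_2]\le4(\int k_2)\int k_2A/r^2\le Cr_0^{\eta/2}\mathcal D[k_2]$.

**Step 3: the main kernel.** By construction,
$$-(k_1/r)'\ge(2-\eta)k_1/r^2-Cr_0^{\eta-3}1_{[r_0/2,r_0]}.$$
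Use (17) and integrate by parts. Then apply (18) and Cauchy–Schwarz:
$$\begin{aligned}\mathcal D[k_1]&\ge\int k_1\frac{2A+2(2-\eta)B}{r^2}\,dr-Cr_0^{\eta-3}\int_{r_0/2}^{r_0}B\,dr\\ &\ge\Big(1-\frac\eta2\Big)\mathcal N[k_1]-Cr_0^{\eta-3}\int_{r_0/2}^{r_0}B\,dr .\end{aligned}$$

On $[r_0/2,r_0]$ we have $Y_+\ge\varepsilon r_0/6$, so $B\le C\log(6/(\varepsilon r_0))\,A$ there. On the same interval, $k_2\ge2^{-10}r_0^{\eta/2-1}$. By (19), the subtracted term is at most
$$Cr_0^{\eta/2}\log(6/(\varepsilon r_0))\,\mathcal D[k_2],$$
which is at most $\mathcal D[k_2]$ for small $r_0$. Thus $(1-\eta/2)\mathcal N[k_1]\le\mathcal D[k]$, and
$$\mathcal N[k]^{1/2}\le\mathcal N[k_1]^{1/2}+\mathcal N[k_2]^{1/2}\le\big[(1-\eta/2)^{-1/2}+Cr_0^{\eta/4}\big]\mathcal D[k]^{1/2}.$$
Since $(1-\eta/2)^{-1}<1+\eta$, the lemma follows. ∎

### 5.3 Proof that $I\ge J$

Put $\kappa=1-\eta$. Take $r_0$ small enough that Lemma 9 holds and $\kappa\int k<1$. For any $g\in\mathcal P$, extend $u=u_g$ almost everywhere by $u(-x)=-u(x)$ and $u(x+2)=u(x)+2$. Define
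$$F(g)=-\kappa\alpha\int_0^1k(r)\Big\langle\log\Big(\varepsilon+\frac{u(x+r)-u(x)}r\Big)\Big\rangle dr.\tag{20}$$

**$F$ is a test functional.** Let $\operatorname{lg}$ be a smooth function on $\mathbb R$ that equals $\log(\varepsilon+z)$ for $z\ge0$ and is constant for $z\le-1$. Then (20) corresponds to $f_0=0$ and
$$K(x,v;y,w)=-\kappa\alpha\sum_{(\tilde y,\tilde w)}k(|\tilde y-x|)\operatorname{lg}\frac{\tilde w-v}{\tilde y-x}.$$
The sum is over the three images $(y,w)$, $(-y,-w)$ and $(2-y,2-w)$. This kernel is symmetric. It is $C^3$ because $k(r)$ is a multiple of $r^{10}$ near $0$.

**$F$ has type $+1$.** Let $\Pi=\Pi_\theta$, $x=x_i$ and $v\in[\theta_i,\theta_{i+1}]$. For each image of a point $(x_j,\theta_j)$ with $\tilde y\ne x$, monotonicity makes the argument of $\operatorname{lg}$ nonnegative. Put $m=\tilde w-v+\varepsilon(\tilde y-x)$. Summing over these images,
$$f_v=\frac{\kappa\alpha}n\sum\frac{k(|\tilde y-x|)}m,\qquad f_{vv}=\frac{\kappa\alpha}n\sum\frac{k(|\tilde y-x|)}{m^2}\ge c.$$
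In $f_v$, the terms with $\tilde y>x$ are nonnegative and those with $\tilde y<x$ are nonpositive. So $f_v^2$ is at most the sum of the squares of the two partial sums. Applying Cauchy–Schwarz to each gives
$$f_v^2/\alpha\le\kappa\Big(\frac1n\sum_{j\ge1}k(j/n)\Big)f_{vv}.$$
Since $\kappa\int k<1$, (T1) follows. At $(0,0)$ and $(1,1)$ the images cancel in pairs in $f_v$, which gives (T2).

**The Hamiltonian is negative.** If $g$ has an $L^2$ density, then
$$f(x,v)=-\kappa\alpha\int_{-1}^1k(|r|)\operatorname{lg}\frac{u(x+r)-v}r\,dr .$$
At $v=u(x)$ this gives
$$(g+\varepsilon)f_v=\kappa\alpha\int_0^1k\,\frac{Y_+-Y_-}r\,dr,\qquad f_{vv}\,g+f_{xv}=\kappa\alpha\int_{-1}^1\frac{k(|r|)\,(g(x)-g(x+r))}{(u(x+r)-u(x)+\varepsilon r)^2}\,dr.$$
The first identity gives $\int_0^1f_v^2g^2\le\kappa^2\alpha^2\mathcal N[k]$. Multiply the second by $g(x)$, integrate, and symmetrize in $x$ and $x+r$; the result is $\kappa\alpha\mathcal D[k]$. Lemma 9 then yields
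$$\mathcal H_F(g)\le\kappa^2\alpha\mathcal N[k]-\kappa\alpha\mathcal D[k]\le-\kappa\alpha\eta^2\,\mathcal D[k].$$

The maximizer supplied by Proposition 8 therefore has $\mathcal D[k]=0$, so it is Lebesgue measure. Since $F(\mathrm{Leb})\le0\le I(\mathrm{Leb})$, we conclude that $I\ge F$ on all of $\mathcal P$.

**Removing the regularization.** Fix $g\in\mathcal P$. By Jensen's inequality, the average in (20) lies in $[\log\varepsilon,\log(1+\varepsilon)]$. As $r\to0$, the difference quotients of $u$ converge almost everywhere to $g_{\rm ac}$. They are bounded in $L^1$, so the logarithms are uniformly integrable. Hence this average converges to $\int_0^1\log(\varepsilon+g_{\rm ac})$.

As $r_0\to0$ and then $\eta\to0$, the measure $k(r)\,dr$ converges to $\delta_0$. Thus $I(g)\ge-\alpha\int\log(\varepsilon+g_{\rm ac})$. Letting $\varepsilon\to0$ gives $I\ge J$.

### 5.4 Proof that $I\le J$

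Let $(\bar g_t)_{t\ge0}$ be a smooth positive solution of $\partial_t\bar g=\bar g''$ on $[0,1]$, with Neumann boundary conditions and mass $1$. Put $\phi_t=-\alpha/\bar g_t$. Direct computation gives
$$\partial_t\phi=\phi''+\frac2\alpha\phi'^2\bar g,\qquad \frac d{dt}J(\bar g_t)=-\frac1\alpha\int\phi'^2\bar g^2.\tag{21}$$
For $\varepsilon\in[0,1]$, set
$$F_t(g)=\int\phi_t\,dg-\frac\varepsilon2\int_0^1(u_g(x)-x)^2dx,\qquad \Psi_\varepsilon(t)=\max_{\mathcal P}(F_t-I).$$
This test functional has $K=0$ and $f=\phi_t(1)-\phi_t'(x)v-\frac\varepsilon2(v-x)^2$. For $\varepsilon>0$ it has type $-1$, because $q\le-\varepsilon$ and $\phi_t'$ vanishes at $0$ and $1$.

Using $g^2\ge2\bar gg-\bar g^2$ and (21), we get, uniformly for $t\in[0,T]$,
$$\mathcal H_{F_t}(g)=\int\Big[\Big(\varepsilon+\frac{f_v^2}\alpha\Big)g^2+(\phi''-\varepsilon)g\Big]dx\ge\int\partial_t\phi\,dg+\frac d{dt}J(\bar g_t)-C\varepsilon .$$

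The function $\Psi_\varepsilon$ is Lipschitz on $[0,T]$. Wherever it is differentiable, $\Psi_\varepsilon'(t)=\int\partial_t\phi\,dg$ for *every* maximizer $g$. Choosing the maximizer from Proposition 8 gives
$$\frac d{dt}\big[\Psi_\varepsilon(t)+J(\bar g_t)\big]\le C\varepsilon.$$
Integrate over $[0,T]$, let $\varepsilon\to0$, and then let $T\to\infty$. Since $\bar g_T\to1$ uniformly and $\min I=0$, we obtain $\Psi_0(0)\ge-\alpha-J(\bar g_0)$.

Let $g^*$ maximize $\int\phi_0\,dg-I(g)$. Since $I\ge J$,
$$-\alpha-J(\bar g_0)\le\int\phi_0\,dg^*-I(g^*)\le\int\phi_0\,dg^*-J(g^*)\le-\alpha-J(\bar g_0).$$
The last inequality is $y-1-\log y\ge0$ applied to $y=g^*_{\rm ac}/\bar g_0$. It is strict unless $g^*=\bar g_0$. Hence $I(\bar g_0)=J(\bar g_0)$.

Finally, let $g\in\mathcal P$ be arbitrary, and let $g_t$ be its Neumann heat evolution. For $t>0$ we have just shown that $I(g_t)=J(g_t)$, and Jensen's inequality gives $J(g_t)\le J(g)$. Lower semicontinuity of $I$ yields $I(g)\le J(g)$. This proves Theorem 7. ∎

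## 6. Proof of Theorem 1

Use the representation in Lemma 3. We show that $(\pi^n,g^\theta)$ satisfies the LDP with rate function $\mathcal G+J$. Formula (3) then follows by contraction.

The sequence is exponentially tight, because $\tau_i\le T_R$. So it suffices to prove matching bounds for shrinking neighbourhoods of each point $(\pi,g)$ [DZ, Theorem 4.1.11]. Write $\beta_g=\beta(\tau_g)$. This function is nonincreasing, and $(x,g)\mapsto\beta_g(x)$ is jointly lower semicontinuous.

**Upper bound.** Let $\phi$ be continuous with $\phi<\beta_g$ on $[0,1]$. By lower semicontinuity, $\beta_{\tilde g}-\phi\ge c>0$ for all $\tilde g$ near $g$. For $g^\theta$ in such a neighbourhood,
$$\log E\big[e^{n\int\phi\,d\pi^n}\mid\theta\big]=\sum_i\big[p(\beta(\tau_i)-\phi(x_i))-p(\beta(\tau_i))\big].$$
By Chebyshev's inequality and Theorem 7, the local decay rate at $(\pi,g)$ is at least
$$J(g)+\int\phi\,d\pi+\int_0^1[p(\beta_g)-p(\beta_g-\phi)]\,dx .$$

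Take $\phi=\phi_m-\chi$, where $\phi_m\uparrow\beta_g$ are continuous and $\chi>0$ is continuous. Since $p$ is decreasing, $p(\beta_g-\phi)\le p(\chi)$. Let $m\to\infty$ and use
$$\inf_\chi\Big\{\int\chi\,d\pi+\int_0^1p(\chi)\,dx\Big\}=\int_0^1s(\pi_{\rm ac})\,dx .$$
To see this identity, minimize pointwise over Borel functions with values in $[1/R,R]$, taking the value $1/R$ on a null set carrying the singular part of $\pi$. Then approximate by continuous functions and let $R\to\infty$.

The local decay rate is thus at least $J(g)+\mathcal G(\pi,g)$.

**Lower bound.** First let $\pi=\rho\,dx$ with $\rho$ continuous and positive. Given $\theta$, replace the law of each $\xi_i$ by the equilibrium law with mean $\rho(x_i)$. Under the new law, $\pi^n\to\pi$ in probability. The relative entropy of this change is $n\mathcal G(\pi,g^\theta)+o(n)$, uniformly in $\theta$, and $\mathcal G(\pi,\cdot)$ is continuous. The entropy inequality and Theorem 7 give the lower bound at $(\pi,g)$.

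It remains to approximate a general pair of finite cost by such pairs, without increasing $\mathcal G+J$ in the limit. This takes three steps.

1. Move any atom of $g$ at $1$ to $1-\varepsilon$. This preserves $J$ and increases $\mathcal G$ by at most $C\varepsilon$. Now $\beta_g$ is continuous at $1$.
2. Move any atom of $\pi$ at a discontinuity of $\beta_g$ slightly to the right, to a continuity point. This does not increase $\mathcal G$. Now $\beta_g$ is continuous $\pi$-almost everywhere.
3. Replace $\pi$ by its Neumann heat evolution $\pi_t$. Then $\int\beta_g\,d\pi_t\to\int\beta_g\,d\pi$ as $t\to0$. Also $\int s(\pi_t)\ge\int s(\pi_{\rm ac})$, since $s$ is increasing and concave.

This proves (3).

If $\pi$ is absolutely continuous, then $\mathcal G(\pi,\cdot)$ is either continuous or identically infinite. Since heat smoothing does not increase $J$, the infimum may be restricted to smooth positive $g$. This gives (4). ∎
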